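\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\s{\sigma}
\def\hs{\hat\sigma}
\def\z{\zeta}
\def\om{\omega}
\def\la{\langle}
\def\ra{\rangle}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\Xt{\widetilde{X}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\pagestyle{plain}

\title{Random characteristic polynomials:\\ the roots inside and near a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(z)=\det(X-z)$, where $X$ is an $n\times n$ matrix of iid centered entries of variance $1/n$, for example $\pm n^{-1/2}$. We show that the number of roots of $f$ in a smooth domain $\Omega$ inside the unit disc differs from $n|\Omega|/\pi$ by at most
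\[ n^{1/4+o(1)} \]
in $L^2$. The exponent is optimal. Up to the factor $n^{o(1)}$, this proves the perimeter bound for the number variance (``class I hyperuniformity'') left open by Cipolloni, Erd\H{o}s and Kolupaiev. We also count the roots in annular sectors of any width down to $n^{-1+o(1)}$, the scale at which the closest roots to a circle should appear.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the position, relative to a fixed curve, of the roots of the random polynomial
\begin{equation}\label{eq:def-f} f(z)=\det(X-z),\qquad X=n^{-1/2}(\chi_{ab})_{a,b=1}^n . \end{equation}
Here the $\chi_{ab}$ are iid copies of a random variable $\chi$ with $\E\chi=0$, $\E|\chi|^2=1$ and all moments finite. We assume either that $\chi$ is real (the \emph{real case}) or that $\E\chi^2=0$ (the \emph{complex case}).

For a polynomial with iid \emph{coefficients}, the roots near the unit circle are well understood. Michelen and Sahasrabudhe \cite{MS} proved the conjecture of Shepp and Vanderbei \cite{SV} that, for Gaussian coefficients, their distances to the circle form a Poisson process in the limit. Cook, Nguyen, Yakir and Zeitouni \cite{CNYZ} extended this to sub-Gaussian coefficients. The principle behind these results is that separate short arcs of the circle behave almost independently. In this paper we establish a quantitative form of this principle for \eqref{eq:def-f}, which is far from linear in the underlying randomness.

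Let $N(\Omega)$ be the number of roots of $f$ in a domain $\Omega$ inside the unit disc. The circular law \cite{girko,bai,TVK} says that $N(\Omega)\sim n|\Omega|/\pi$, where $|\Omega|$ is the area. For independent points the variance of $N(\Omega)$ would have order $n$. The roots of $f$ are expected to be much more rigid. Only the roughly $\sqrt n$ roots next to $\partial\Omega$ should matter, and the variance should have order $\sqrt n$. This \emph{perimeter law} goes back to work of Martin and Yalcin \cite{MY} on Coulomb systems, and is also called class I hyperuniformity. For complex Gaussian entries, Kostlan's theorem \cite{kostlan} shows that the variance for the disc $|z|<r$ is $(1+o(1))r\sqrt{n/\pi}$.

Much less is known without exact formulas. The local circular law of Bourgade, Yau and Yin \cite{BYY} bounds the variance by $n^{1+o(1)}$. The first power saving is due to Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK}, who obtained $n^{1-1/40+o(1)}$ in the complex case and $n^{1-1/106+o(1)}$ in the real case, and left the order $\sqrt n$ as an open problem. For the two-dimensional Coulomb gas, Lebl\'e \cite{leble} saved a power of $\log n$. We obtain the optimal exponent, and we locate the mean to the same accuracy.

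\begin{theorem}\label{thm:main}
Let $\Omega$ be a domain with $C^2$ boundary whose closure lies in the open unit disc. In the real case, assume that $\partial\Omega$ is transversal to $\R$ wherever they meet. Then for every $\gamma>0$,
\[ \E\Big(N(\Omega)-\frac{n|\Omega|}{\pi}\Big)^2=O(n^{1/2+\gamma}). \]
\end{theorem}

The same method applies to the question of Shepp and Vanderbei for \eqref{eq:def-f}. An annulus of width $1/n$ should contain a bounded number of roots. We show that the circular law holds almost down to this width, although neighbouring roots are about $n^{-1/2}$ apart.

\begin{theorem}\label{thm:thin}
Fix $r\in(0,1)$, $\gamma>0$ and a closed interval $\Theta\subseteq[0,2\pi]$ of positive length, with $\Theta\subset(0,\pi)$ in the real case. Let $S=\{z: r\le|z|<r+\tau,\ \arg z\in\Theta\}$, where $n^{-1+\gamma}\le\tau\le(1-r)/2$. Then
\[ \frac{N(S)}{n|S|/\pi}\to1 \]
in $L^2$, as $n\to\infty$.
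\end{theorem}

\begin{corollary}
For fixed $r\in(0,1)$ and $\gamma>0$, with probability $1-o(1)$ some root of $f$ lies within $n^{-1+\gamma}$ of the circle $|z|=r$.
\end{corollary}

\subsection{A heuristic and an outline of the proof}

By the argument principle, $N(\Omega)$ is a sum of increments of $\arg f$ over about $\sqrt n$ arcs of length $n^{-1/2}$. It would suffice to show that two arcs at distance $d\,n^{-1/2}$ have covariance at most about $1/d$.

First reveal all but the last $m=n^{\eps}$ rows of $X$. Near each arc, $f$ is then a known function times the determinant of an $m\times m$ matrix whose entries are \emph{linear} in the hidden variables. This returns us to the setting of \cite{MS,CNYZ}, where we can compare with Gaussians and show that separate arcs nearly decouple. What remains is a conditional mean. It is smooth in the revealed entries, even when $\chi$ is discrete, so we can afford to add a Gaussian component of variance $n^{-1/2}$ to $\chi$.

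Now average $\log|f|$ over a portion $s$ of this Gaussian component. An exact integral formula shows that the averaged increment along one arc is deterministic up to an error $(ns)^{-1/2}$. This error enters the covariance \emph{squared}. The portion we averaged over contributes $ns/d^2$, by It\^o's formula and the near-orthogonality of singular vectors at different points. Taking $ns=d$ gives $1/d$.

Several ingredients come from earlier work. The local laws we need are quoted in Fact~\ref{fact:local}. Adding a Gaussian component and matching moments is the standard route to universality \cite{EY}. Using singular vector overlaps to decouple different points $z$ is an idea of Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}. Determinants of Gaussian analytic matrices were studied by Krishnapur \cite{krishnapur}, and our integral formula is a relative of the double integrals of Ben Arous and P\'ech\'e \cite{BP}.

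\subsection{Further questions}

Our estimates lose factors of $n^{o(1)}$, so they give neither the constant in the perimeter law nor a Poisson limit. We expect both to be universal.

\begin{conj}
In the complex case, $\Var N(\Omega)\sim|\partial\Omega|\sqrt n/(2\pi^{3/2})$. In both cases, for $r\in(0,1)$, the set $\{n(|\z|-r): f(\z)=0,\ \im\z\ge0\}$ converges to a Poisson process of intensity $r$.
\end{conj}

\section{Reduction to the boundary}\label{sec:reduction}

In this section we state four lemmas and deduce Theorem~\ref{thm:main} from them.

Fix a small $\eps>0$ and put $m=\lceil n^\eps\rceil$. We write $A\lesssim B$ if $|A|\le Cm^{C'}B$, where $C'$ is an \emph{absolute} constant and $C$ may depend on $\eps$, $\chi$ and the geometry. In particular $\log n\lesssim1$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$. We write $A\prec B$ if $|A|\le n^\delta B$ w.o.p.\ for every $\delta>0$. The $L^2$ norm of a random variable is $\|\cdot\|_2$.

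Let $Y=Y(z)=X-z$ have singular values $\s_1\le\dots\le\s_n$ and unit singular vectors with $Yv_j=\s_ju_j$. For $\eta>0$ put
\[ G=\begin{pmatrix}-i\eta&Y\\Y^*&-i\eta\end{pmatrix}^{-1}. \]
Let $q=q(z,\eta)$ be the positive solution of $q((q+\eta)^2+|z|^2)=q+\eta$. In the range considered below, $q$ is bounded above and away from $0$.

\begin{fact}\label{fact:local}
For each $c_0>0$ there are $c_1,B>0$ such that the following hold uniformly for $|z|,|w|\le1-c_0$, $m/n\le\eta\le1$ and $j,k\le c_1n$.
\begin{enumerate}
\item \textbf{Local law} \cite{BYY}, \cite[\S3]{CES}. W.o.p.\ all entries of $G$ are $O(1)$, and the number of singular values in $[0,\eta]$ has order $n\eta$. Moreover $\|u_j\|_\infty\prec n^{-1/2}$ and, for $a,b\le n$,
\[ G_{ab}-iq\mathbf 1_{a=b}\prec(n\eta)^{-1/2},\qquad \tr\eta(YY^*+\eta^2)^{-1}-nq\prec\eta^{-1}. \]
\item \textbf{Left--right overlaps} \cite[\S2, \S4]{CEHS}. We have $\la u_j,v_k\ra\prec n^{-1/2}+\mathbf 1_{j=k}\,j/n$ and
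\begin{equation}\label{eq:regular} \tr Y^*(YY^*+\eta^2)^{-1}+n\bar z\,\frac{q}{q+\eta}\prec\eta^{-1/2}. \end{equation}
\item \textbf{Overlaps at two points} \cite[\S1]{CEK}, extending \cite{CEX}. We have
\[ |\la u_j(z),u_k(w)\ra|^2+|\la v_j(z),v_k(w)\ra|^2\prec\frac1{n|z-w|^2}. \]
\item \textbf{Least singular value} \cite{TV}. We have $\PP(\s_1\le n^{-B})=O(n^{-10})$.
\end{enumerate}
\end{fact}

Estimate \eqref{eq:regular} is the local law of \cite{CEHS} for regular observables, applied to the off-diagonal identity block. Parts (1)--(3) depend on $\chi$ only through bounds on its moments, so they apply to the $n$-dependent laws used below. (The density hypothesis in \cite{CEK} is used there only in Girko's formula.) By a net argument, the bounds involving $\eta$ hold for all $z,\eta$ simultaneously. By (1), w.o.p.\ $\s_j\ge cj/n$ for all $j\ge Cm$.

For an oriented arc $\Gamma$ with right-hand unit normal $\nu$, define
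\[ \Fl_\Gamma(F)=\int_\Gamma\partial_\nu F\,|dz|,\qquad \Lambda(z)=\log|f(z)|-\frac{n|z|^2}{2}. \]
If $g$ is holomorphic and non-zero on $\Gamma$, the \emph{flux} $\Fl_\Gamma(\log|g|)$ is the increment of $\arg g$ along $\Gamma$. All our arcs have bounded length and curvature. Hence $\Fl_\Gamma(\log|z-\lambda|)=O(1)$ uniformly in $\lambda\in\C$, and $\Fl_\Gamma(\Lambda)=O(n)$ always. This crude bound lets us discard events of probability $O(n^{-10})$. We also use a standard consequence of the Jensen and Borel--Carath\'eodory inequalities \cite[\S3.9]{titchmarsh}.

\begin{fact}\label{fact:jensen}
Suppose $g$ is holomorphic, $g(z_0)\ne0$, and $|g(z)|\le e^L|g(z_0)|$ for $|z-z_0|\le4\rho$, where $L\ge1$. Then $g$ has $O(L)$ zeros $\lambda$ within $2\rho$ of $z_0$, and $g'/g=\sum_\lambda(z-\lambda)^{-1}+O(L/\rho)$ within $\rho$ of $z_0$. In particular, $\Fl_I(\log|g|)=O(L)$ for an arc $I\ni z_0$ of bounded curvature and length at most $\rho\le1$.
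\end{fact}

Call a $C^2$ arc $\Gamma\subset\{|z|\le1-c_0\}$ \emph{admissible} if its curvature is at most $1/c_0$ and its length inside any disc of radius $y$ is at most $y/c_0$. In the real case we also require that $|\im z|\ge c_0n^{-1/4}$ on $\Gamma$, and that its length inside any strip $|\im z|\le y$ is at most $y/c_0$. Translation by at most $n^{-1/2}$ preserves admissibility, after halving $c_0$. All estimates are uniform over admissible arcs.

We need two modifications of $X$. For the first, let $X'$ denote the first $n-m$ rows of $X$, and let $\E'$ denote expectation given $X'$. Replace the last $m$ rows by independent centered \emph{complex} Gaussians of variance $1/n$, let $\Lambda^{\C}$ be the resulting version of $\Lambda$, and put
\[ U(z)=\E'\Lambda^{\C}(z),\qquad \Fl_\Gamma(U)=\E'\Fl_\Gamma(\Lambda^{\C}). \]

For the second, put $t=n^{-1/2}$ and
\[ \tilde\chi=\xi\chi+\sqrt t\,g . \]
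Here $\xi,\chi,g$ are independent, $g$ is a standard real or complex Gaussian according to the case, and $\xi$ equals $(1-t)^{-1}$ with probability $(1-t)^3$ and $0$ otherwise. Since $\E\xi^2=1-t$ and $\E\xi^3=1$, all mixed moments of $\tilde\chi$ and $\chi$ of order at most three agree. Those of order four differ by $O(t)$. Let $\Xt,\widetilde\Lambda,\widetilde U$ be built from $\tilde\chi$.

Any matrix with an independent Gaussian summand, whose entries are iid with variance at least $t/(2n)$, satisfies
\begin{equation}\label{eq:least} \PP(\s_1\le x)\le n^3x . \end{equation}
Indeed, if $\s_1\le x$ then some row is within $\sqrt n\,x$ of the span of the others. So Fact~\ref{fact:local}(4) also holds for $\Xt$.

In the following four lemmas $\Gamma$ is admissible.

\begin{lemma}\label{lem:rows}
We have $\|\Fl_\Gamma(\Lambda)-\Fl_\Gamma(U)\|_2\lesssim n^{1/4}$, and the same holds for $\widetilde\Lambda$ and $\widetilde U$.
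\end{lemma}

\begin{lemma}\label{lem:smooth}
There is a deterministic smooth radial function $\kappa$, supported in $|z|\le n^{-1/2}$, with $\int|\kappa|=O(1)$ and $\int|\nabla\kappa|\lesssim\sqrt n$, such that $\|\Fl_\Gamma(U)-\Fl_\Gamma(\kappa*U)\|_2\lesssim1$.
\end{lemma}

\begin{lemma}\label{lem:compare}
We have $\|\Fl_\Gamma(\kappa*U)\|_2\lesssim\|\Fl_\Gamma(\kappa*\widetilde U)\|_2+n^{1/4}$.
\end{lemma}

\begin{lemma}\label{lem:divisible}
We have $\|\Fl_\Gamma(\kappa*\widetilde\Lambda)\|_2\lesssim n^{1/4}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Note that $\Fl_\Gamma(\kappa*F)=\int\kappa(y)\Fl_{\Gamma+y}(F)\,dy$. So Lemma~\ref{lem:rows}, applied to translates of $\Gamma$, and Lemma~\ref{lem:divisible} give $\|\Fl_\Gamma(\kappa*\widetilde U)\|_2\lesssim n^{1/4}$. Lemmas~\ref{lem:compare}, \ref{lem:smooth} and \ref{lem:rows} now give
\begin{equation}\label{eq:flux} \|\Fl_\Gamma(U)\|_2+\|\Fl_\Gamma(\Lambda)\|_2\lesssim n^{1/4} \end{equation}
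for every admissible $\Gamma$.

For each $n$, the domain $\Omega$ is an increasing limit of inner parallel domains whose boundaries almost surely contain no root. Our bounds are uniform over these, so we may assume $\partial\Omega$ has this property. Then
\[ N(\Omega)-\frac{n|\Omega|}{\pi}=\frac1{2\pi}\Fl_{\partial\Omega}(\Lambda). \]
In the complex case $\partial\Omega$ is a union of $O(1)$ admissible arcs. In the real case there remains the part where $|\im z|\le n^{-1/4}$. By transversality, it consists of $O(n^{1/4})$ arcs $I$ of length at most $n^{-1/2}$. We show that each has $\|\Fl_I(\Lambda)\|_2\lesssim1$.

Fix $z_0\in I$ and $\eta=m/n$. The function $\frac12\log\det(YY^*+\eta^2)-n|z|^2/2$ is an upper bound for $\Lambda$. By \eqref{eq:regular}, its gradient is $\lesssim\sqrt n$ w.o.p. At $z_0$ it exceeds $\Lambda$ by
\[ \frac12\sum_j\log(1+\eta^2/\s_j^2)\lesssim1, \]
with probability $1-O(n^{-10})$, by Fact~\ref{fact:local}(1) and (4). Hence $\Lambda(z)-\Lambda(z_0)\le L$ for $|z-z_0|\le4n^{-1/2}$, with $L\lesssim1$. Now apply Fact~\ref{fact:jensen} to $f(z)e^{-n\bar z_0z}$, whose log-modulus is $\Lambda(z)+n|z-z_0|^2/2$ plus a constant.

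Thus $\|\Fl_{\partial\Omega}(\Lambda)\|_2\lesssim n^{1/4}$. Taking $\eps$ small in terms of $\gamma$ completes the proof.
\end{proof}

\section{The last rows}\label{sec:rows}

Here we prove Lemmas~\ref{lem:rows} and \ref{lem:smooth}. The arguments apply equally to $X$ and $\Xt$. Let $Y'(z)$ be the first $n-m$ rows of $Y(z)$, let $Y^+$ be the pseudo-inverse of $Y'$, and let $P(z)$ be the orthogonal projection onto $\ker Y'(z)$. The next lemma is derived from Fact~\ref{fact:local}(1)--(3) in Appendix~\ref{sec:details}.

\begin{lemma}\label{lem:kernel}
There is an event $\cG$, determined by $X'$ and holding w.o.p., on which the following hold for all $|z|,|w|\le1-c_0/2$. The matrix $Y'(z)$ has full rank, and
\begin{enumerate}
\item $\|Y^+e_a\|\lesssim\sqrt n$, $\ Y^+_{ba}\lesssim1$ and $\|Pe_b\|\lesssim n^{-1/2}$ for all $a,b$;
\item $\|\nabla P(z)\|\lesssim\sqrt n$;
\item $\|P(z)P(w)\|\lesssim(\sqrt n\,|z-w|)^{-1}$.
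\end{enumerate}
\end{lemma}

\subsection{A local factorization}

We work on $\cG$. Put $\rho=n^{-1/2}m^{-C}$, with $C$ an absolute constant so large that $P$ varies by at most $1/10$ over distances $8\rho$. Cut $\Gamma$ into $\lesssim\sqrt n$ arcs $I$ of length $\rho$, the last possibly shorter. Pick $z_I\in I$, and let the columns of $K_0$ be an orthonormal basis of $\ker Y'(z_I)$.

For $|z-z_I|\le8\rho$, the square matrix $\binom{Y'(z)}{K_0^*}$ is invertible. Let $K_I(z)$ be the last $m$ columns of its inverse. This is a holomorphic basis of $\ker Y'(z)$ with $K_0^*K_I=\mathrm{Id}$. So $K_I^*K_I$ has eigenvalues in $[1,2]$. Since $K_I=PK_I$, each row of $K_I$ has norm $\lesssim n^{-1/2}$.

Let $A$ and $E$ be the last $m$ rows of $\sqrt nX$ and of the identity. Block multiplication gives
\begin{equation}\label{eq:factor} f(z)=n^{-m/2}\det\binom{Y'(z)}{K_0^*}\det\Xi_I(z),\qquad \Xi_I(z)=(A-\sqrt n\,zE)K_I(z). \end{equation}
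Let $\Xi_I^g$ be obtained by replacing the entries of $A$ with copies of $g$, and $\Xi_I^{\C}$ by replacing them with standard complex Gaussians. Given $X'$, all three matrices have the same mean, which has norm $\lesssim1$. By standard moment bounds, w.o.p.\ they have norm $\lesssim1$ throughout the disc.

Call a Gaussian $m\times m$ complex matrix, or a pair of them placed side by side, \emph{tame} if its rows are independent, its mean has norm $\lesssim1$, and its covariance $\Sigma$ as a real vector has eigenvalues in $[1/4,2]$.

\begin{lemma}\label{lem:tame}
A tame matrix satisfies $\PP(\s_1(\Xi)\le x)\lesssim x^2$. In a tame pair, this holds conditionally on the other matrix. Let $F$ be $\log|\det\Xi|$, or the product of these over a tame pair. Then every partial derivative of order $k$ of $\E F$, in the entries of the mean and of $\Sigma$, is $O_k(m^4)$.
\end{lemma}

\begin{proof}
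If $\s_1\le x$, some row is within $\sqrt m\,x$ of the span of the others. Its component along a normal to that span has bounded density in $\C$. This proves the first claim, which in turn gives $\|F\|_2=O(m^4)$.

A derivative of the Gaussian density with mean $\mu$ is that density times a polynomial in $O_k(1)$ entries of $\Sigma^{-1}$ and $\Sigma^{-1}(x-\mu)$. These have bounded moments, so Cauchy--Schwarz finishes the proof.
\end{proof}

The matrix $\Xi_I^{\C}(z)$ is tame. In the real case the covariance of $\Xi^g_I(z)$ has extra terms, linear in $K_I^TK_I$. The columns of $\overline{K_I(z)}$ lie in $\ker Y'(\bar z)$, so Lemma~\ref{lem:kernel}(3) bounds these terms by $\lesssim(\sqrt n|\im z|)^{-1}\lesssim n^{-1/4}$. Hence $\Xi^g_I(z)$ is tame too.

By Cauchy's estimate, $\Xi_I^g$ has Lipschitz constant $\lesssim1/\rho$ near $I$, w.o.p. A union bound over points spaced $x\rho$ apart gives, for $x\ge1/n$,
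\begin{equation}\label{eq:small-on-arc} \PP\Big(\min_{z\in I}\s_1(\Xi_I^g(z))\le x\ \Big|\ X'\Big)\lesssim x . \end{equation}

To pass from $\Xi_I$ to $\Xi_I^g$ we use Zaitsev's theorem \cite{zaitsev}, in the coupling form supplied by Strassen's theorem.

\begin{fact}\label{fact:zaitsev}
Let $V$ be a sum of independent centered vectors in $\R^d$, each of norm at most $L$. For every $\lambda>0$, one can couple $V$ with a centered Gaussian $V^g$ of the same covariance so that
\[ \PP(|V-V^g|>\lambda)\le Cd^{5/2}\exp\big(-\lambda/(Cd^{5/2}L)\big), \]
where $C$ is absolute.
\end{fact}

\subsection{Proofs of Lemmas~\ref{lem:rows} and \ref{lem:smooth}}

\begin{proof}[Proof of Lemma~\ref{lem:rows}]
Put $a_I=\Fl_I(\log|\det\Xi_I|)$, and define $a_I^g$ and $a_I^{\C}$ likewise. By \eqref{eq:factor}, these are always $O(n)$, and on $\cG$
\[ \Fl_\Gamma(\Lambda)-\Fl_\Gamma(U)=\sum_I(a_I-\E'a_I^{\C}). \]
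Define
\[ \delta_{IJ}=\frac1{\sqrt n}\Big(\frac1{|z_I-z_J|}+\frac1{|z_I-\bar z_J|}+\frac1{|\im z_I|}+\frac1{|\im z_J|}\Big), \]
keeping only the first term in the complex case. Admissibility gives $\sum_{I,J}\min\{1,\delta_{IJ}\}\lesssim\sqrt n$. So it suffices to prove
\begin{equation}\label{eq:pair} \E\big[\mathbf 1_\cG\,(a_I-\E'a_I^{\C})(a_J-\E'a_J^{\C})\big]\lesssim\min\{1,\delta_{IJ}\}. \end{equation}

We have $\s_1(\Xi_I(z_I))\ge\s_1(Y(z_I))$. So Facts~\ref{fact:local}(4) and \ref{fact:jensen} show that $a_I\lesssim1$ with probability $1-O(n^{-10})$. The same holds for $a_I^g$ and $a_I^{\C}$, conditionally on $X'$, by Lemma~\ref{lem:tame}. This proves \eqref{eq:pair} unless $\delta_{IJ}\le m^{-C}$ for a large absolute $C$. We call such a pair \emph{separated}, and assume from now on that $I,J$ are separated.

\smallskip
\emph{Passing to Gaussians.} Expand $K_I$ in powers of $(z-z_I)/(8\rho)$ and keep $\lceil\log^2n\rceil$ terms. The error for $|z-z_I|\le4\rho$ is smaller than any power of $n$. Do the same for $K_J$. By Cauchy's estimate, the coefficient matrices have rows of norm $\lesssim n^{-1/2}$.

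The retained coefficients of $AK_I$ and $AK_J$ form a vector of dimension $\lesssim1$, which is a sum of one independent term for each entry of $A$. Truncate these entries at $m$ and recenter them. This changes the entries (w.o.p.) and their covariances by less than any power of $n$, and the terms now have norm $\lesssim n^{-1/2}$. So Fact~\ref{fact:zaitsev} gives a coupling in which, w.o.p.,
\begin{equation}\label{eq:coupling} \|\Xi_I-\Xi_I^g\|\le\beta,\qquad\|\Xi_J-\Xi_J^g\|\le\beta \end{equation}
on the respective discs of radius $4\rho$, where $n^{-1/2}\le\beta\lesssim n^{-1/2}$.

Let $x_I=\min_I\s_1(\Xi_I^g)$. If $x_I\ge2\beta$, then along $I$ the eigenvalues of $(\Xi_I^g)^{-1}\Xi_I$ stay within $\beta/x_I$ of $1$. The argument of its determinant therefore changes by $O(m\beta/x_I)$. Thus
\[ a_I-a_I^g\lesssim\min\{1,\beta/x_I\} \]
with probability $1-O(n^{-10})$. By \eqref{eq:small-on-arc}, the right side has expectation $\lesssim n^{-1/2}$. So we may replace $a_I,a_J$ by $a_I^g,a_J^g$ in \eqref{eq:pair}, at a cost $\lesssim n^{-1/2}\lesssim\delta_{IJ}$.

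\smallskip
\emph{The Gaussian estimate.} For $z$ near $I$ and $w$ near $J$, write the covariance of $(\Xi_I^g(z),\Xi_J^g(w))$ as $\Sigma_0+\Sigma_1$. Here $\Sigma_0$ is the covariance of independent copies of $\Xi_I^{\C}(z)$ and $\Xi_J^{\C}(w)$. The matrix $\Sigma_1$ is linear in $K_I^*K_J$ and, in the real case, in $K_I^TK_J$, $K_I^TK_I$ and $K_J^TK_J$. So $\|\Sigma_1\|\lesssim\delta_{IJ}$ by Lemma~\ref{lem:kernel}(3). These products are holomorphic or antiholomorphic in each variable, so each derivative costs a factor $O(1/\rho)$. The same cost applies to derivatives of $\Sigma_0$ and of the mean.

For $\theta\in[0,1]$, the pair with this mean and covariance $\Sigma_0+\theta\Sigma_1$ is tame. Let $H_\theta(z,w)$ be the expected product of its two values of $\log|\det|$. Lemma~\ref{lem:tame} and the chain rule give
\begin{equation}\label{eq:interp} \nabla_z^k\nabla_w^k\,\partial_\theta H_\theta\lesssim\delta_{IJ}\,\rho^{-2k}\qquad(k=1,2). \end{equation}
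For $\theta=0,1$, one derivative in each of $z,w$ may be taken inside the expectation, because Lemma~\ref{lem:tame} bounds the differentiated product in $L^{3/2}$. Integrating \eqref{eq:interp} with $k=1$ over $I\times J\times[0,1]$ gives
\[ \E'[a_I^ga_J^g]-\E'a_I^{\C}\,\E'a_J^{\C}\lesssim\delta_{IJ}. \]
The same interpolation for a single matrix gives $\E'a_I^g-\E'a_I^{\C}\lesssim\delta_{IJ}$, and likewise for $J$. Together these prove \eqref{eq:pair}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
On $\cG$, by \eqref{eq:factor}, $U+n|z|^2/2$ is a harmonic function plus $h_I=\E'\log|\det\Xi_I^{\C}|$ on the disc $|z-z_I|\le4\rho$. By Lemma~\ref{lem:tame} and Cauchy's estimate, there is an absolute $C_1$ such that
\begin{equation}\label{eq:h} |\nabla^kh_I|=O_k\big(m^{C_1}(m^{C_1}/\rho)^k\big)\qquad\text{for all }k. \end{equation}
Fix an integer $k\ge\max\{3,1/\eps\}$. Take a fixed smooth radial function supported in the unit disc, with integral $1$ and vanishing moments of orders $1,\dots,k-1$. A linear combination of dilates of a bump function will do. Let $\kappa$ be its rescaling to radius $\rho\,m^{-C_1-1}$, still with integral $1$.

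Convolution with $\kappa$ preserves harmonic functions and $|z|^2$. By Taylor's theorem and \eqref{eq:h}, $\nabla(\kappa*h_I-h_I)\lesssim\rho^{-1}m^{-k}\lesssim1$ on $I$. Integrating along $\Gamma$ proves the lemma.
\end{proof}

\section{Adding a Gaussian component}

The function $\Lambda$ has logarithmic singularities in the entries of $X$. Averaging over the last rows removes them, and this is what makes the following comparison possible.

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
For $\theta\in[0,1]$, let each entry of $\sqrt nX$ independently have the law of $\chi$ with probability $\theta$, and that of $\tilde\chi$ otherwise. Lemma~\ref{lem:kernel} holds uniformly in $\theta$. Put $W=\Fl_\Gamma(\kappa*U)$, a function of $X'$ that is always $O(n)$. Let $\phi(\theta)=\E W^2$.

Suppose $\cG$ holds, and add $x$ to the entry $(a,b)$ of $X'$. Then $Y'$ becomes $Y'(\mathrm{Id}+xY^+e_ae_b^T)$. Let $K$ be an orthonormal basis of $\ker Y'(z)$. Up to a term independent of $x$, the value $U(z)$ becomes
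\[ \log|1+xY^+_{ba}|+\E'\log\big|\det\big((A^{\C}-\sqrt n\,zE)K_x\big)\big|, \]
where $A^{\C}$ has standard complex Gaussian entries and
\[ K_x=K-\frac{x\,Y^+e_ae_b^TK}{1+xY^+_{ba}}. \]
By Lemma~\ref{lem:kernel}(1), $K_x$ is holomorphic on a disc $|x|\le m^{-C}$, where it satisfies $\|K_x-K\|\le1/10$ and $\sqrt n\|EK_x\|\lesssim1$. So the Gaussian matrix above is tame. By Lemma~\ref{lem:tame}, the derivatives of $U(z)$ in $x$ of orders $1,\dots,5$ are $\lesssim1$ for $|x|\le2n^{-1/4}$. Those of $W$ are therefore $\lesssim\sqrt n$.

Let $W_{ab}(x)$ be $W$ with the entry $(a,b)$ set equal to $x$. Since $|X_{ab}|\le n^{-1/4}$ w.o.p., the derivatives of $W_{ab}$ of orders $1,\dots,5$ are w.o.p.\ $\lesssim\sqrt n$ on $|x|\le n^{-1/4}$. This last event does not involve $X_{ab}$. On it, the derivatives of $W_{ab}^2$ of those orders are $\lesssim\sqrt n|W_{ab}(0)|+n$. Also $\|W_{ab}(0)\|_2\lesssim\sqrt\phi+\sqrt n$. Now
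\[ \phi'(\theta)=\sum_{a\le n-m}\sum_{b\le n}\Big(\E W_{ab}(\chi/\sqrt n)^2-\E W_{ab}(\tilde\chi/\sqrt n)^2\Big). \]
Expand each term about $0$ to fourth order. The terms of order at most three cancel, and so
\[ \phi'\lesssim n^2\big(tn^{-2}+n^{-5/2}\big)\big(\sqrt{n\phi}+n\big)\lesssim\sqrt\phi+\sqrt n . \]
It follows that $\max\phi\lesssim\phi(0)+\sqrt n$, which proves the lemma.
\end{proof}

\section{An integral formula for the expected log-determinant}

Let $Z$ be an $n\times n$ matrix of iid standard \emph{complex} Gaussians, also in the real case. For a deterministic matrix $Y$ and $s>0$, define
\[ \Phi_s(Y)=\E\log\big|\det\big(Y+\sqrt{s/n}\,Z\big)\big|. \]
This is smooth in $Y$ and depends only on its singular values. We first evaluate it, and then bound its derivatives.

\subsection{The value of $\Phi_s$}

\begin{lemma}\label{lem:formula}
Suppose that $\eta\mapsto\log\det(YY^*+\eta^2)-n\eta^2/s$ attains its maximum at $\eta_*>0$. Put $T=\sum_j\eta_*^4/(\s_j^2+\eta_*^2)^2$. If $T$ exceeds an absolute constant, then
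\[ 2\Phi_s(Y)=\log\det(YY^*+\eta_*^2)-\frac{n\eta_*^2}{s}+\frac12+O(T^{-1/2}). \]
\end{lemma}

\begin{proof}
By scaling we may take $s=n$. By continuity we may assume the numbers $\om_j=\s_j^2$ are distinct and positive. Put
\[ Q(v)=\prod_j(v+\om_j),\qquad S(v)=\log Q(v)-v,\qquad v_*=\eta_*^2 . \]

Let $g$ now be a standard complex Gaussian. Let $k(\om,\cdot)$ be the density of $|\sqrt\om+g|^2$, and put $\mathcal Kp(\om)=\int k(\om,x)p(x)\,dx$. The eigenvalues of $(Y+Z)(Y+Z)^*$ have joint density
\[ \frac1{n!}\det\big[k(\om_i,\lambda_j)\big]\prod_{i<j}\frac{\lambda_j-\lambda_i}{\om_j-\om_i}; \]
see \cite{KO}. The operator $\mathcal K$ is unitriangular on polynomials of degree less than $n$. So the product above equals $\det[\mathcal K^{-1}\ell_i(\lambda_j)]$, where $\ell_i$ are the Lagrange polynomials with $\ell_i(\om_j)=\mathbf 1_{i=j}$. Andr\'eief's identity then gives
\begin{equation}\label{eq:andreief} 2\Phi_n(Y)=\sum_j\mathcal T\ell_j(\om_j),\qquad\text{where }\mathcal Tp=\mathcal K\big(\log x\cdot\mathcal K^{-1}p\big). \end{equation}

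To compute $\mathcal T$, take a small real $a$ and weight the law of $\z=\sqrt\om+g$ by $(1+a)^{-1}e^{a|\z|^2/(1+a)}$. The result is $e^{a\om}$ times the complex Gaussian law with mean $(1+a)\sqrt\om$ and variance $1+a$. Under that law,
\[ \E\log|\z|^2=\log\om+2\log(1+a)+\int_\om^\infty e^{-(1+a)y}\frac{dy}y . \]
By Frullani's integral for $\log(1+a)$, this says that $p(x)=e^{ax}$ satisfies
\[ \mathcal Tp(\om)=p(\om)\log\om+2\int_0^\infty\big(p(\om)-p(\om-y)\big)\frac{e^{-y}dy}{y}+\int_\om^\infty p(\om-y)\frac{e^{-y}dy}{y}. \]
Comparing coefficients of powers of $a$ proves the same formula for every polynomial $p$.

Insert this in \eqref{eq:andreief}. The sum $\sum_j\ell_j(\om_j-y)$ is the trace of a translation on polynomials of degree less than $n$. It therefore equals $n$, and the middle terms cancel. Since $\ell_j(-v)=Q(v)/((v+\om_j)Q'(-\om_j))$, we obtain
\[ 2\Phi_n(Y)=S(0)+\int_0^\infty\sum_j\operatorname*{Res}_{w=-\om_j}\frac{e^{S(v)-S(w)}}{(w-v)^2}\,dv . \]

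Compare the sum of residues with the integral along $\re w=v_*$, closed to the left. When $v<v_*$, this contour also encloses the pole $w=v$, whose residue is $-S'(v)$. These poles contribute $\int_0^{v_*}S'=S(v_*)-S(0)$. After an integration by parts in $w$, we reach the exact formula
\begin{equation}\label{eq:exact} 2\Phi_n(Y)=S(v_*)+\frac1{2\pi i}\int_0^\infty\!\int_{\re w=v_*}\frac{-S'(w)}{w-v}\,e^{S(v)-S(w)}\,dw\,dv . \end{equation}

It remains to estimate the double integral. We have $S'(v_*)=0$ and $S''(v_*)=-T/v_*^2$. Also $|S''|\le T/v_*^2$ on $\re w=v_*$, and $|S'''|\le16T/v_*^3$ on $\re w\ge v_*/2$. Substitute $v=v_*(1+x/\sqrt T)$ and $w=v_*(1+iy/\sqrt T)$. For $|x|,|y|\le T^{1/6}$, the integrand with respect to $dx\,dy/2\pi$ is
\[ \frac{iy}{iy-x}\,e^{-(x^2+y^2)/2}\Big(1+O\Big(\frac{|y|+|x|^3+|y|^3}{\sqrt T}\Big)\Big). \]
Everywhere its modulus is at most $|e^{S(v)-S(w)}|$. Concavity of $S$ gives $e^{S(v)-S(v_*)}=O(e^{-|x|/4})$. The inequality $1+\theta b\ge(1+b)^\theta$, for $\theta\in[0,1]$ and $b\ge0$, gives
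\[ |e^{S(v_*)-S(w)}|\le(1+y^2/T)^{-T/2}=O\big((1+y^2)^{-4}\big). \]
So the second term of \eqref{eq:exact} equals
\[ \frac1{2\pi}\iint\frac{y^2}{x^2+y^2}e^{-(x^2+y^2)/2}\,dx\,dy+O(T^{-1/2})=\frac12+O(T^{-1/2}).\qedhere \]
\end{proof}

\subsection{The derivatives of $\Phi_s$}

Put $\hs_j=\max\{\s_j,\sqrt{s/n}\}$. For two matrices $Y_1,Y_2$ define
\[ \cO(Y_1,Y_2)=\sum_{j,k}\frac{|\la u_j(Y_1),u_k(Y_2)\ra|\,|\la v_j(Y_1),v_k(Y_2)\ra|}{\hs_j(Y_1)\,\hs_k(Y_2)} . \]
Let $\partial_{ab}$ be the holomorphic (Wirtinger) derivative in the entry $(a,b)$.

\begin{lemma}\label{lem:derivs}
For matrices with distinct positive singular values,
\[ \Big|\sum_{a,b}\partial_{ab}\Phi_s(Y_1)\,\overline{\partial_{ab}\Phi_s(Y_2)}\Big|\le\cO(Y_1,Y_2),\qquad\Big|\sum_{a,b}\partial_{ab}^2\Phi_s(Y)\Big|\le C\,\cO(Y,\bar Y). \]
\end{lemma}

\begin{proof}
Write $\Phi_s=\phi(x)$ with $x_j=\log\s_j$, and put $\theta_j=\s_j/\hs_j$. Take $Y$ diagonal. By Schur's formula, $\det(Y+\sqrt{s/n}Z)$ is $\s_j+\z$ times a factor not involving $\s_j$. Given the other rows, $\z$ is a centered complex Gaussian of variance at least $s/n$. By rotation invariance, $\E\log|\s_j+\z|=\E\max\{x_j,\log|\z|\}$. Hence
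\[ 0\le\partial_j\phi=\PP(|\z|<\s_j)\le\theta_j^2,\qquad0\le\partial_j^2\phi\le2\theta_j^2 . \]
In particular $|\partial\Phi_s/\partial\s_j|\le1/\hs_j$. The first claim follows, because
\[ \partial_{ab}\Phi_s=\frac12\sum_j\frac{\partial\Phi_s}{\partial\s_j}\,\overline{u_j(a)}\,v_j(b). \]

The function $\Phi_s(\mathrm{diag}(e^{x_j}))$ is plurisubharmonic in $x\in\C^n$ and independent of $\im x$. So $\phi$ is convex, and $|\partial_j\partial_k\phi|\le2\theta_j\theta_k$. Now write $\Phi_s=\psi(\om)$ with $\om_j=\s_j^2$, and denote derivatives of $\psi$ by subscripts. Our bounds become
\[ |\psi_j|\le\hs_j^{-2},\qquad \s_j\s_k|\psi_{jk}|\le C/(\hs_j\hs_k). \]
We claim that also
\[ \s_j\s_k\,\frac{|\psi_j-\psi_k|}{|\om_j-\om_k|}\le\frac C{\hs_j\hs_k}. \]
If $\om_k>2\om_j$, the left side is at most $C\s_j/(\s_k\hs_j^2)$, and $\s_j/\s_k\le\hs_j/\hs_k$. If $\om_j<\om_k\le2\om_j$, note that by symmetry $\psi_k(\om)$ is $\psi_j$ evaluated with $\om_j$ and $\om_k$ exchanged. The claim then follows from the mean value theorem.

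Consider a direction $V$, written in the singular bases of $Y$. Holomorphic derivatives of the eigenvalues of $YY^*$ are computed with $Y^*$ held fixed. Second-order perturbation theory then shows that the holomorphic second derivative of $\Phi_s$ along $V$ is
\[ \sum_{j,k}\s_j\s_k\psi_{jk}V_{jj}V_{kk}+\sum_{j\ne k}\s_j\s_k\frac{\psi_j-\psi_k}{\om_j-\om_k}V_{jk}V_{kj}. \]
For the entry $(a,b)$ we have $V_{jk}=\overline{u_j(a)}v_k(b)$. The sums of $V_{jj}V_{kk}$ and of $V_{jk}V_{kj}$ over $a,b$ both have modulus $|\la u_j,\bar u_k\ra||\la v_j,\bar v_k\ra|$. This gives the second claim.
\end{proof}

\section{Using the integral formula}

We now prove Lemma~\ref{lem:divisible}. Let $X^\circ$ have iid entries distributed as $\xi\chi/\sqrt n$. Let $B_s$ be an independent matrix of Brownian motions of variance $s/n$, real or complex according to the case. For $0\le s\le t$ put
\[ X_s=X^\circ+B_{t-s},\qquad\Lambda_s(z)=\Phi_s(X_s-z)-\frac{n|z|^2}2 . \]
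Thus $X_0=\Xt$ and $\Lambda_0=\widetilde\Lambda$. Fact~\ref{fact:local} applies to $X_s/\alpha$, where $\alpha=\sqrt{1-s}$. All quantities below have polynomially bounded moments, so bounds holding w.o.p.\ also hold in $L^2$.

\begin{lemma}\label{lem:gradient}
For $m^2/n\le s\le t$ and $z\in\Gamma$, we have $\|\nabla(\kappa*\Lambda_s)(z)\|_2\lesssim s^{-1/2}$.
\end{lemma}

\begin{proof}
Let $Y=X_s-\z$ with $|\z-z|\le n^{-1/2}$. The function in Lemma~\ref{lem:formula} is strictly concave in $\eta^2$. Its critical point is given by
\[ \tr\eta(YY^*+\eta^2)^{-1}=n\eta/s . \]
By Fact~\ref{fact:local}(1), w.o.p.\ the solution $\eta_*$ has order $s$, and $T\ge cns$. Moreover, with $q=q(\z/\alpha,\eta_*/\alpha)$, we have $\eta_*-sq/\alpha\prec1/n$. Since $\alpha^2+s=1$, this gives
\[ \frac q{q+\eta_*/\alpha}-\alpha^2\prec\frac1n . \]

Let $2F(\z)$ be the maximum value. As $\eta_*$ is a critical point, its dependence on $\z$ does not affect the gradient. So by \eqref{eq:regular},
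\[ \partial_\z F=-\frac12\tr Y^*(YY^*+\eta_*^2)^{-1}=\frac{n\bar\z}{2\alpha^2}\cdot\frac q{q+\eta_*/\alpha}+\mathcal E,\qquad\mathcal E\prec s^{-1/2}. \]
Hence $F-n|\z|^2/2$ has gradient $\prec s^{-1/2}$.

By Lemma~\ref{lem:formula}, $\Lambda_s=F-n|\z|^2/2+1/4+O((ns)^{-1/2})$. So $\Lambda_s$ oscillates by $\prec(ns)^{-1/2}$ on our disc. To finish, recall that $\int\nabla\kappa=0$ and $\int|\nabla\kappa|\lesssim\sqrt n$.
\end{proof}

\begin{lemma}\label{lem:overlap}
For $n^{-50}\le s<t$ and $|\z|,|\z'|\le1-c_0/2$,
\[ \|\cO(X_s-\z,X_s-\z')\|_2\lesssim\Big(n^2+\frac ns\Big)\min\Big\{1,\frac1{n|\z-\z'|^2}\Big\}. \]
\end{lemma}

\begin{proof}
Since $\s_j\ge cj/n$ for $j\ge Cm$, we have $\sum_j\hs_j^{-1}\lesssim n+\sqrt{n/s}$ w.o.p. The terms with $j,k\le c_1n$ are then bounded using Fact~\ref{fact:local}(3). For $k>c_1n$ we have $\hs_k\ge c$, and by Cauchy--Schwarz the numerators sum over $k$ to at most $1$. These terms contribute $\lesssim n+\sqrt{n/s}$, which is within the stated bound. The terms with $j>c_1n$ are symmetric.
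\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:divisible}]
Put $s_0=n^{-50}$. The matrices $X_0-\z$ and $X_{s_0}-\z+\sqrt{s_0/n}\,Z$ differ in norm by $O(n^{-25})$ w.o.p. By \eqref{eq:least}, both have $\s_1\ge n^{-20}$ with probability $1-O(n^{-17})$, and both values of $\log|\det|$ have $L^4$ norm $O(n^2)$. Hence $\|\Lambda_0(\z)-\Lambda_{s_0}(\z)\|_2=O(n^{-2})$, and we may replace $\Lambda_0$ by $\Lambda_{s_0}$.

At the other end, Lemma~\ref{lem:gradient} gives $\|\Fl_\Gamma(\kappa*\Lambda_t)\|_2\lesssim t^{-1/2}=n^{1/4}$. The interval $[s_0,t]$ splits into $O(\log n)$ intervals $[s,s']$ with $s'\le2s$. So it suffices to show, for each of them, that
\begin{equation}\label{eq:block} \|\Fl_\Gamma(\kappa*(\Lambda_s-\Lambda_{s'}))\|_2\lesssim n^{1/4}. \end{equation}

The heat equation for $\Phi_s$ is $\partial_s\Phi_s=\frac1n\sum\partial_{ab}\bar\partial_{ab}\Phi_s$. In the complex case the operator on the right is the generator of $B$, so $\Lambda_s(\z)$ is a martingale as $s$ decreases. In the real case the generator is $\frac1{2n}\sum(\partial_{ab}+\bar\partial_{ab})^2$, and It\^o's formula leaves the drift $\frac1n\re\sum\partial_{ab}^2\Phi_s$.

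For $s<t$, the singular values of $X_s-\z$ are almost surely distinct and positive. By Lemma~\ref{lem:derivs}, the drift is at most $\frac Cn\cO(X_s-\z,X_s-\bar\z)$. The covariation rate of the martingale parts at $\z$ and $\z'$ is at most $\frac2n\cO(X_s-\z,X_s-\z')$. In the real case we must add the same expression with $\bar\z'$ in place of $\z'$.

For $z\in\Gamma$, split
\[ \partial_\nu\big(\kappa*(\Lambda_s-\Lambda_{s'})\big)(z)=M_z+R_z \]
into its martingale and drift parts. Put $\bar s=\max\{s,1/n\}$. Let $d(z,w)=|z-w|$ in the complex case and $d(z,w)=\min\{|z-w|,|z-\bar w|\}$ in the real case. Lemma~\ref{lem:overlap} and $\int|\nabla\kappa|\lesssim\sqrt n$ give
\begin{equation}\label{eq:cov} \E M_zM_w\lesssim n\bar s\min\{n,\,d(z,w)^{-2}\},\qquad\|R_z\|_2\lesssim r(z). \end{equation}
Here $r=0$ in the complex case and $r(z)=\sqrt n\,\bar s/|\im z|^2$ in the real case. By admissibility and $\bar s\le n^{-1/2}$,
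\[ \int_\Gamma r\,|dz|\lesssim n^{3/4}\bar s\le n^{1/4}. \]
This deals with the drift.

We also have $\|M_z\|_2\lesssim\bar s^{-1/2}+r(z)$. For $s\ge m^2/n$ this follows from Lemma~\ref{lem:gradient} at $s$ and $s'$. For smaller $s$ it follows from \eqref{eq:cov} with $w=z$. Combining this with \eqref{eq:cov} gives
\[ \E M_zM_w\lesssim\min\Big\{\frac1{\bar s},\frac{n\bar s}{d(z,w)^2}\Big\}+\frac{r(z)+r(w)}{\sqrt{\bar s}}+r(z)r(w). \]
Now integrate over $\Gamma\times\Gamma$. Splitting at $d(z,w)=\sqrt n\,\bar s$ shows that the first term contributes $\lesssim\sqrt n$. The others contribute $\lesssim n^{3/4}\bar s^{1/2}+n^{3/2}\bar s^2\lesssim\sqrt n$. This proves \eqref{eq:block}.
\end{proof}

\section{Proof of Theorem~\ref{thm:thin}}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We may assume $\gamma<1/10$, and we take $\eps$ small compared with $\gamma$. The argument below is uniform for $r$ in compact subsets of $(0,1)$. So by cutting $S$ into thinner sectors we may assume $\tau\le2n^{-1+\gamma}$. Put $p=\tau\sqrt n$.

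Let $\Gamma$ be the inner arc of $S$. Cut it into arcs $I$ as in Section~\ref{sec:rows}, and cut $S$ radially into the corresponding cells $S_I$. On $\cG$, let $N_I=N(S_I)$ and $N_I^g$ be the numbers of zeros of $\det\Xi_I$ and $\det\Xi_I^g$ in $S_I$. By Fact~\ref{fact:jensen}, both are $\lesssim1$ with probability $1-O(n^{-10})$. Put
\[ \mu_I=\frac1{2\pi}\int_{S_I}\Delta h_I=\frac{n|S_I|}\pi+\frac1{2\pi}\int_{S_I}\Delta U . \]
By \eqref{eq:h}, $\mu_I\lesssim p$.

Use the coupling \eqref{eq:coupling}. If $N_I$ or $N_I^g$ is non-zero, then $\s_1(\Xi_I^g)\lesssim p$ somewhere on $I$. By \eqref{eq:small-on-arc}, this has probability $\lesssim p$. If $N_I\ne N_I^g$, then the linear homotopy from $\Xi_I^g$ to $\Xi_I$ is singular somewhere on $\partial S_I$, so $\s_1(\Xi_I^g)\le\beta$ there. By the proof of \eqref{eq:small-on-arc}, this has probability $\lesssim n^{-1/2}$.

For separated $I,J$ these bounds multiply, by the conditional estimate in Lemma~\ref{lem:tame}. So replacing $N_I,N_J$ by $N_I^g,N_J^g$ changes
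\[ \E[\mathbf 1_\cG(N_I-\mu_I)(N_J-\mu_J)] \]
by $\lesssim pn^{-1/2}$. The zero-counting measure of $\det\Xi$ is $\frac1{2\pi}\Delta\log|\det\Xi|$. Hence \eqref{eq:interp} with $k=2$, together with its one-matrix version, bounds the Gaussian expression by $\lesssim p^2\delta_{IJ}$. There are $\lesssim\sqrt n$ pairs that are not separated, and each contributes $\lesssim p$. Summing, we obtain
\begin{equation}\label{eq:thin} \E\Big[\mathbf 1_\cG\Big(N(S)-\frac{n|S|}\pi-\frac1{2\pi}\int_S\Delta U\Big)^2\Big]\lesssim p\sqrt n=n\tau . \end{equation}

Finally, let $S'$ be the sector over $\Gamma$ of width $n^{-0.6}$. On $\cG$ we have $\nabla\Delta U\lesssim n^{3/2}$, by \eqref{eq:h}. So the averages of $\Delta U$ over $S$ and $S'$ differ by $\lesssim n^{0.9}$. The integral $\int_{S'}\Delta U$ is the flux of $U$ through $O(1)$ admissible arcs. By \eqref{eq:flux}, the average over $S'$ is therefore $\lesssim n^{0.85}$ in $L^2$. Thus $\|\mathbf 1_\cG\int_S\Delta U\|_2\lesssim n^{0.9}|S|$. Together with \eqref{eq:thin}, this gives
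\[ \Big\|\frac{N(S)}{n|S|/\pi}-1\Big\|_2\lesssim n^{-\gamma/2}+n^{-1/10}, \]
and the theorem follows for $\eps$ small enough.
\end{proof}

\appendix

\section{Details for Section~\ref{sec:rows}}\label{sec:details}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
We prove the bounds w.o.p.\ for fixed $z,w$, together with $\|Y^+\|\le n/2$. Given this last bound, all the quantities involved are locally Lipschitz with constant $n^{O(1)}$. A net argument then gives all $z,w$ at once.

\smallskip
(1) The number $\|Y^+e_a\|^{-1}$ is the distance from row $a$ of $Y'$ to the span of the other rows; compare \cite{TVK}. Project this row onto an $m$-dimensional subspace orthogonal to the others, and multiply by $\sqrt n$. If the result has conditional mean $\mu$, then its squared norm is $m+|\mu|^2$ up to an error $\prec\sqrt m+|\mu|$. This is the usual moment bound for linear and quadratic forms. Hence $\|Y^+e_a\|^2\le2n/m$ w.o.p., and so $\|Y^+\|\le n/2$.

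Put $\eta=m^3/n$ and $\mathcal I=\{n-m+1,\dots,n\}$. By Fact~\ref{fact:local}(1), $\|G_{\mathcal{II}}-iq\|\prec m^{-1/2}$, so $G_{\mathcal{II}}^{-1}$ is bounded. The analogue $G'$ of $G$ for the matrix $Y'$ has entries
\[ G'_{xy}=G_{xy}-G_{x\mathcal I}G_{\mathcal{II}}^{-1}G_{\mathcal Iy}\lesssim1 . \]
Since $P\preceq\eta^2(Y'^*Y'+\eta^2)^{-1}$, we get $\|Pe_b\|^2\le\eta|G'_{n+b,n+b}|\lesssim1/n$.

For $\s\ge1/n$ we have
\[ 0\le\frac1\s-\frac\s{\s^2+\eta^2}\le n\eta\cdot\frac\eta{\s^2+\eta^2}. \]
Expanding in the singular vectors of $Y'$ and applying Cauchy--Schwarz gives
\[ |Y^+_{ba}-G'_{n+b,a}|\le n\eta\,|G'_{aa}G'_{n+b,n+b}|^{1/2}\lesssim1 . \]

\smallskip
For (2) and (3), we expand a unit vector $k\in\ker Y'$ in the singular vectors of $Y$. The vector $Yk$ is supported on $\mathcal I$. Since $A$ is independent of $P$, part (1) gives
\[ \|Yk\|\le n^{-1/2}\|AP\|+\|EP\|\lesssim n^{-1/2}. \]
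Also $\s_j\la v_j,k\ra=\la u_j,Yk\ra$. By Fact~\ref{fact:local}(1), we can therefore write
\begin{equation}\label{eq:expand} k=\sum_{j\le c_1n}b_jv_j+k',\qquad b_j\lesssim1/j,\qquad\|k'\|\lesssim n^{-1/2}. \end{equation}
As $\sum_j|b_j|\lesssim1$, part (3) follows from \eqref{eq:expand} at $z$ and $w$, and Fact~\ref{fact:local}(3).

\smallskip
For (2), let $D$ be the first $n-m$ rows of the identity, so that $Y'=DY$. Differentiating $Y'P=0$ gives $\|\nabla P\|\le C\|Y^+DP\|$. For positive definite $M$ we have $D^*(DMD^*)^{-1}D\preceq M^{-1}$. Using also $\|Y^+\|\le n$, we get
\[ \|Y^+Dk\|^2\le2\la Dk,(Y'Y'^*+n^{-2})^{-1}Dk\ra\le2\sum_j\frac{|\la u_j,k\ra|^2}{\s_j^2+n^{-2}} . \]
By \eqref{eq:expand} and Fact~\ref{fact:local}(2), $\la u_j,k\ra\lesssim n^{-1/2}$ for $j\le c_1n$. These terms contribute $\lesssim\sum_jn/j^2\lesssim n$. The remaining terms contribute $O(1)$. This proves (2).
\end{proof}

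\end{document}
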